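\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath,hyperref}
\def\Z{{\mathbb{Z}}}
\def\C{{\mathbb{C}}}
\def\HH{{\mathcal{H}}}
\def\CC{{\mathcal{C}}}
\def\eps{\varepsilon}
\def\hs{{\mathbf{s}}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Area law in arbitrary dimension]
{Area law for the entanglement entropy of locally gapped
frustration-free systems in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 81P42, 82B10. Secondary: 47A58, 82B20.}

\begin{abstract}
We prove the area law for frustration-free, locally gapped quantum lattice
systems in every dimension. If the ground state is unique, the entanglement
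entropy of an arbitrary region is at most a constant times the size of its
boundary, and so is every R\'enyi entropy of positive order. The interaction
terms need not commute, and nothing is assumed about the density of states or
about local topological order. Degenerate ground spaces and infinite systems
are also treated. The proof rests on a convergent expansion of the ground state
projection in which the norm of a term is exponentially small in the number of
its local factors.
\end{abstract}
\maketitle

\section{Introduction}

A basic question about a many body ground state is how its entanglement entropy
(EE) grows with the size of a region. For a cube of side $\lambda$ in a large
$d$-dimensional system, a typical vector has EE of order $\lambda^d$. Ground
states often have EE of order $\lambda^{d-1}$ only. This is the {\em area law},
see \cite{ECP} for a survey.

For free fermions the question reduces to Szeg\"o type asymptotics and is well
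understood. Gioev and Klich \cite{Gi,GK} and Wolf \cite{Wolf} showed that a
Fermi surface produces a logarithmic violation of the area law. A fractal Fermi
surface produces a violation by a power of $\lambda$ \cite{Gi,GK}. The exact
coefficient of $\lambda^{d-1}\log\lambda$ was obtained in \cite{LSS} from
Sobolev's proof of the Widom conjecture \cite{Sob}. All these systems are
gapless. The introduction to \cite{Gi} singles out interacting systems in
dimension $d>1$ as the difficult case, in which only solvable examples such as
the Kitaev model \cite{HIZ} were understood. The {\em area law conjecture}
asserts that for a short range Hamiltonian with a unique ground state, a
spectral gap excludes every violation of the area law.

For $d=1$ the conjecture was proved by Hastings \cite{Has}, and the bound was
improved in \cite{ALV,AKLV}. For $d=2$, Anshu, Arad and Gosset \cite{AAG}
considered frustration-free Hamiltonians which are {\em locally gapped}, that is,
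whose restrictions to rectangles have a uniform gap. They proved the bound
$\lambda^{1+o(1)}$ for a straight cut of length $\lambda$. Their proof applies a
polynomial approximation theorem for one dimensional systems along the cut, and
is thus tied to $d=2$. A recent preprint \cite{OAI} proves the area law on the
square lattice from the gap of the full Hamiltonian alone.

For $d\geq3$, the results known to us either concern special models or require
information other than a gap. Examples are bounds on the density of states or
the specific heat \cite{Mas,BC}, local topological order \cite{MZ}, two-body
frustration-free interactions of qubits \cite{BOE}, and a gapped path to a state
already known to obey the area law \cite{AMV}. In the negative direction,
Kuwahara \cite{Ku} reports that in high dimensions the conjecture is false for
R\'enyi entropies of order $\alpha<1$.

In this paper we prove the area law for frustration-free, locally gapped systems
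in every dimension. To state the result, let $\psi$ be a unit vector describing
spins in a box $\Lambda\subset\Z^d$, and let $A\subset\Lambda$. Denote by
$\mu_1\geq\mu_2\geq\cdots$ the eigenvalues of the reduced density matrix of
$\psi$ on $A$. The number of nonzero $\mu_i$ is the Schmidt rank of $\psi$. The
EE and the R\'enyi entropies are
$$
  S_1(\psi,A)=-\sum_i\mu_i\log\mu_i,\qquad
  S_\alpha(\psi,A)=\frac1{1-\alpha}\log\sum_i\mu_i^\alpha\quad(\alpha\neq1),
$$
and $S_\alpha$ is nonincreasing in $\alpha>0$. Let $\partial A$ be the set of
nearest neighbor edges joining $A$ to $\Lambda\setminus A$. We show that if
$\psi$ is the unique ground state of a frustration-free, locally gapped
Hamiltonian, then
\begin{equation}\label{area}
   S_\alpha(\psi,A)\leq C\,|\partial A|
\end{equation}
for every $\alpha>0$, with $C$ independent of $\Lambda$ and $A$. To our
knowledge this is new for all $d\geq3$, already when $\alpha=1$ and $A$ is half
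of a cube. For $d=2$ and $\alpha=1$ it is contained in \cite{OAI}. We do not
settle the conjecture for general frustrated Hamiltonians in $d\geq3$, or under
a gap assumption on the full Hamiltonian only.

In \cite{Gi} the entropy is controlled through an estimate, in terms of the
boundary, for the part of the Fermi projection which couples a region to its
complement. Our basic estimate, Theorem~\ref{thmapprox}, plays this role for the
many body ground state projection $P$. We expand $P$ in products of local
operators. Up to a factor $e^{C|\partial A|}$, there are at most $\kappa^n$
terms of order $n$, each of norm at most $\eps^n$, and each has at most
$\kappa n$ local factors. Here $\kappa$ depends only on $d$, while $\eps$ can be
made arbitrarily small. It is essential that the number of factors is linear in
$n$. The usual locality estimates need a ball of radius of order $n$, and hence
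of order $n^d$ sites, to reach the same accuracy.

The expansion is the new element of the proof, and the other ingredients are
taken from earlier work. The detectability lemma and the accompanying light cone
argument come from \cite{AALV,AAV}. Two further ideas are due to Arad, Landau
and Vazirani \cite{ALV}: choosing the best of several parallel cuts, and
deducing an entropy bound from a low rank approximation of $P$. The latter was
extended to degenerate ground spaces in \cite{ALVV,Ab}. The expansion itself is
similar in spirit to the finite size conditions of classical statistical
mechanics \cite{DS} and to the witness trees of \cite{MT}.

Section~2 contains the statements of the results and of two auxiliary lemmas.
All proofs are given in Section~3.

\section{Main results}

Distances in $\Z^d$ are measured in the maximum norm. A {\em box} is a product
of $d$ finite intervals of integers. Fix integers $d,r\geq1$, $q\geq2$ and a box
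$\Lambda$. For $A\subset\Lambda$ put $\HH_A=\bigotimes_{x\in A}\C^q$. An
operator on $\HH_\Lambda$ is {\em supported in} $V\subset\Z^d$ if it acts only
on the sites of $V\cap\Lambda$. We consider a Hamiltonian
\begin{equation}\label{ham}
    H=\sum_X h_X,\qquad 0\leq h_X\leq I,
\end{equation}
where $X$ runs over the nonempty subsets of $\Lambda$ of diameter at most $r$,
and $h_X$ is supported in $X$. Translation invariance is not assumed. For
$V\subset\Z^d$ let
$$
   H_V=\sum_{X\subset V\cap\Lambda}h_X,
$$
and let $P_V$ be the orthogonal projection onto $\ker H_V$. Then $P_V$ is
supported in $V$, and $P_VP_{V'}=P_{V'}P_V=P_{V'}$ whenever $V\subset V'$. Write
$P=P_\Lambda$. We assume that $H$ is {\em frustration-free},
\begin{equation}\label{ff}
     D:=\dim\ker H\geq1,
\end{equation}
and {\em locally gapped}: for some $0<\gamma\leq1$,
\begin{equation}\label{gap}
     H_B\geq\gamma\,(I-P_B)\qquad\text{for every box }B.
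\end{equation}
Unit vectors in $\ker H$ are called ground states. For an operator $K$ on
$\HH_\Lambda$, let $\rank_AK$ be the least $R$ such that
$K=\sum_{i=1}^Ra_i\otimes b_i$ with $a_i$ acting on $\HH_A$ and $b_i$ on
$\HH_{\Lambda\setminus A}$. This rank is subadditive and submultiplicative.

\begin{theorem}\label{thmapprox}
Assume \eqref{ham}--\eqref{gap}. For every $p\geq1$ there is a constant
$C=C(d,q,r,\gamma,p)$ with the following property. For every $A\subset\Lambda$
and every integer $R\geq1$ there is an operator $K_R$ such that
\begin{equation}\label{approx}
   \rank_AK_R\leq R,\qquad PK_R=P,\qquad
   \|P-K_R\|\leq e^{C|\partial A|}\,R^{-p}.
\end{equation}
\end{theorem}

Our main theorem is deduced from \eqref{approx}.

\begin{theorem}\label{thmarea}
Assume \eqref{ham}--\eqref{gap}. For all $\alpha,\eta>0$ there is a constant
$C=C(d,q,r,\gamma,\alpha,\eta)$ such that the following holds for every
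$A\subset\Lambda$.

(i) There is a ground state $\psi$ with $S_\alpha(\psi,A)\leq C|\partial A|$.

(ii) Every ground state $\psi$ satisfies
$$
    S_\alpha(\psi,A)\leq C|\partial A|+(1+\eta)\log D.
$$
In particular, a unique ground state obeys the area law \eqref{area}.
\end{theorem}

With open boundary conditions $D$ is often large because of edge states, even
though the ground state of the infinite system is unique. This case is covered
by the next statement, in which $\partial A$ is the edge boundary in $\Z^d$.

\begin{corollary}\label{corinf}
Let terms $h_X$ as in \eqref{ham} be given for all $X\subset\Z^d$ of diameter at
most $r$, and let \eqref{gap} hold. Let $\omega$ be a state of the infinite
system with $\omega(h_X)=0$ for all $X$. Assume that in its GNS representation
the only vectors annihilated by all $h_X$ are the multiples of the cyclic vector
$\Omega$. Then, for every $\alpha>0$ and every finite $A\subset\Z^d$,
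$$
    S_\alpha(\Omega,A)\leq C(d,q,r,\gamma,\alpha)\,|\partial A|.
$$
The assumption on $\Omega$ holds, in particular, if $\omega$ is the only state
which vanishes on all $h_X$.
\end{corollary}

\begin{remark}
For a translation invariant interaction, \eqref{gap} says that the Hamiltonians
on boxes with open boundary conditions have a uniform gap. Their kernels may
have any dimension and may contain locally distinguishable states. The proof
uses \eqref{gap} only for cubes of three fixed sizes, of order
$\gamma^{-1}\log(2/\gamma)$, intersected with $\Lambda$. The constants it gives
are polynomial in $\gamma^{-1}$ and $\log q$.
\end{remark}

\begin{remark}
The order in \eqref{area} is {\em sharp}: a product of maximally entangled pairs
of qubits, one pair on each edge, has $S_\alpha=|\partial A|\log2$. The example
$H=0$ shows that a multiple of $\log D$ is needed in Theorem~\ref{thmarea}(ii).
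\end{remark}

\begin{remark}
Along a smooth path of finite range Hamiltonians with uniformly bounded terms
and derivatives, a unique ground state and a uniform gap, $S_1$ changes by
$O(|\partial A|)$ \cite{AMV}. Hence \eqref{area} with $\alpha=1$ extends to all
Hamiltonians, frustrated or not, which are joined by such a path to one
satisfying \eqref{ff} and \eqref{gap}.
\end{remark}

\begin{remark}\label{remferm}
Theorems~\ref{thmapprox} and~\ref{thmarea} also hold for interacting lattice
fermions with $\log_2q$ modes per site and even terms $h_X$. See the end of
subsection~\ref{sub1}.
\end{remark}

Two standard facts are used in the proof of Theorem~\ref{thmapprox}. Replacing
each $h_X$ by the projection onto its range leaves all $P_V$ unchanged and
increases all $H_V$. So we assume from now on that {\em every $h_X$ is an
orthogonal projection}.

A {\em layer of width $t$} is a product of operators $O_i$ supported in pairwise
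disjoint sets $Y_i$ of diameter at most $t$, such that each $O_iP_{Y_i}$ equals
$0$ or $P_{Y_i}$. Let $g=g(d,r)$ bound the number of sets of diameter at most
$r$ which meet a given such set. The sets $X$ in \eqref{ham} can be divided
greedily into $g$ classes, each consisting of pairwise disjoint sets. For a box
$B$, let $W_B$ be the product of all $I-h_X$ with $X\subset B\cap\Lambda$, taken
class by class. Thus $W_B$ is a product of $g$ layers of width $r$.

\begin{lemma}[\cite{AALV,AAV}]\label{lemdl}
Let $\theta=(1+\gamma/g^2)^{-1/2}$. Then $\|W_B^t-P_B\|\leq\theta^t$ for every
box $B$ and every integer $t\geq1$.
\end{lemma}

\begin{lemma}\label{lemcone}
Let $O$ be supported in $X$ and satisfy $OP_X=0$. Let $W$ be a product of at
most $k$ layers of width $t$. If $V$ contains all points at distance at most
$kt$ from $X$, then $OWP_V=0$.
\end{lemma}

Their short proofs are included in subsection~\ref{sub4}.

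\section{Proofs}

\subsection{Proof of Theorem \ref{thmapprox}}\label{sub1}
If $\partial A$ is empty, then $A$ is empty or equals $\Lambda$, and we take
$K_R=P$. So assume $|\partial A|\geq1$.

\smallskip
1. We first cover $\Lambda$ by large cubes. Let $\ell\geq r$ be an integer, to
be chosen in part~2, and put $L=(d+1)\ell$. A {\em block of color}
$c\in\{0,\dots,d\}$ is a cube
$$
   (c\ell,\dots,c\ell)+Lz+\{0,\dots,L-1\}^d,\qquad z\in\Z^d,
$$
which meets $\Lambda$. Let $J$ be the set of all blocks. Blocks of the same
color are disjoint. Moreover,
\begin{equation}\label{cover}
   \text{every set of diameter at most $\ell$ which meets $\Lambda$ lies in a block.}
\end{equation}
Indeed, in each of the $d$ coordinate directions such a set is divided by the
grid of at most one color, and there are $d+1$ colors.

For $B\in J$ put $Q_B=I-P_B$. For $Z\subset J$, let $T_Z$ be the product of the
$P_B$, $B\in Z$, with colors increasing from left to right. Let $Q_Z$ be the
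product of the $Q_B$, $B\in Z$, in the same order. Empty products equal $I$.

Put $T=T_J$. Then $TP=PT=P$. If $\|T\varphi\|=\|\varphi\|$, then $\varphi$ is
fixed by every $P_B$, and so $\varphi\in\ker H$ by \eqref{cover}. Since the
dimension is finite, it follows that $\|T-P\|<1$ and
\begin{equation}\label{limit}
    \lim_{j\to\infty}T^j=P.
\end{equation}

Call a family $\CC\subset J$ {\em closed} if, together with any block, it
contains all blocks of smaller color which meet that block. In this case each
factor of $T$ belonging to $\CC$ commutes with all factors to its left which do
not belong to $\CC$. Hence
\begin{equation}\label{closed}
     T=T_\CC\,T_{J\setminus\CC}.
\end{equation}
Unions of closed families are closed.

For a block $B$, let $B'$ and $B''$ be the cubes consisting of the points at
distance at most $(d+1)L$ and $(2d+2)L$ from $B$, respectively. Let $\CC_B$ be
the smallest closed family containing all blocks which meet $B'$. A chain of
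blocks with decreasing colors has at most $d+1$ members, so all blocks of
$\CC_B$ lie in $B''$.

Finally, let $b$ be an integer bounding the number of blocks at distance at most
$(6d+7)L$ from a given block. We can choose $b$ depending only on $d$, and in
particular independent of $\ell$. Set
\begin{equation}\label{consts}
   \kappa=(4b)^b,\qquad \eps=\kappa^{-1}(2\kappa)^{-p}.
\end{equation}

\smallskip
2. We next prove the local estimate, which is the only place where the gap is
used. Put
$$
    F_B=(I-P_{B'})\,T_{\CC_B}.
$$
We claim that $\ell=\ell(d,r,\gamma,p)$ can be chosen so that, for every block
$B$,
\begin{equation}\label{split}
    F_B=\sum_{E}F_{B,E},\qquad F_{B,E}=F_{B,E}\,Q_E,\qquad
    \|F_{B,E}\|\leq\eps,
\end{equation}
where $E$ runs over the blocks meeting $B''$, and every $F_{B,E}$ is supported
in $B''$.

Let $t=\lfloor(\ell-r)/(2dgr)\rfloor$, and take $\ell$ so large that $t\geq1$.
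Consider a term $h_X$ with $X\subset B'\cap\Lambda$. The points at distance at
most $dgtr$ from $X$ form a set of diameter at most $\ell$. By \eqref{cover}
this set lies in a block $E$. Since $E$ meets $B'$, it belongs to $\CC_B$. Write
$$
   T_{\CC_B}=T_1P_ET_2,
$$
where $T_1$ is the product of the factors whose color is smaller than that of
$E$. Replace each factor $P_{B_1}$ of $T_1$ by $W_{B_1}^t$, and call the result
$W$. All these operators are contractions and $|\CC_B|\leq b$, so
Lemma~\ref{lemdl} gives $\|T_1-W\|\leq b\theta^t$. Blocks of one color are
disjoint, and $T_1$ involves at most $d$ colors. Therefore $W$ is a product of
at most $dgt$ layers of width $r$. By Lemma~\ref{lemcone}, $h_XWP_E=0$. Thus
\begin{equation}\label{clean}
    \|h_XT_{\CC_B}\|\leq b\,\theta^t,\qquad X\subset B'\cap\Lambda.
\end{equation}

For a box $V$, let $H_V^{-1}$ be the operator which vanishes on $\ker H_V$ and
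inverts $H_V$ on the orthogonal complement. It is supported in $V$, satisfies
$H_V^{-1}H_V=I-P_V$, and has norm at most $\gamma^{-1}$ by \eqref{gap}. Let
$\nu=g\,((4d+5)L)^d$; this bounds the number of terms in $H_{B''}$. Summing
\eqref{clean} over the terms of $H_{B'}$ we obtain
$$
    \|F_B\|=\|H_{B'}^{-1}H_{B'}T_{\CC_B}\|\leq\gamma^{-1}\nu\, b\,\theta^t.
$$
The operator $F_B$ is supported in $B''$. Also $F_BP_{B''}=0$, because
$T_{\CC_B}P_{B''}=P_{B''}$. Hence $F_B=F_BH_{B''}^{-1}H_{B''}$. Using
\eqref{cover}, assign to each $X\subset B''\cap\Lambda$ in \eqref{ham} a block
$E(X)$ containing it, and define
$$
    F_{B,E}=F_B\,H_{B''}^{-1}\sum_{X\subset B''\cap\Lambda,\ E(X)=E}h_X.
$$
These operators are supported in $B''$ and add up to $F_B$. They satisfy
$F_{B,E}P_E=0$ and $\|F_{B,E}\|\leq\gamma^{-2}\nu^2b\,\theta^t$. As
$\ell\to\infty$, $\nu$ grows polynomially while $\theta^t$ decays exponentially.
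So \eqref{split} holds for a suitable $\ell$, which we now fix.

\smallskip
3. We derive an identity which can be iterated. Call $U\subset J$ {\em sparse}
if the cubes $B''$, $B\in U$, are pairwise disjoint. For such $U$ put
$$
    G_U=\prod_{B\in U}(I-P_{B'}),\qquad \CC(U)=\bigcup_{B\in U}\CC_B.
$$
For every $Y\subset J$ fix, once and for all, a maximal sparse subfamily
$Y^\flat\subset Y$.

A {\em step} is a triple $s=(U,f,Z)$ in which
\begin{itemize}
\item $U$ is a sparse family,
\item $f$ assigns to each $B\in U$ a block $f(B)$ which meets $B''$,
\item $Z$ is a subset of $J\setminus\CC(U)$.
\end{itemize}
Its {\em source} is $U$, and its {\em target} is the sparse family
$\tau(s)=(f(U)\cup Z)^\flat$. Its operator is
\begin{equation}\label{Ms}
    M_s=(-1)^{|Z|}\Big(\prod_{B\in U}F_{B,f(B)}\Big)\,Q_Z,
    \qquad \|M_s\|\leq\eps^{|U|}.
\end{equation}
The factors $F_{B,f(B)}$ have disjoint supports and so commute. We claim that
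for every sparse $U$
\begin{equation}\label{key}
    G_U\,T=\sum_{s\text{ with source }U}M_s,
    \qquad\text{and}\qquad M_s=M_s\,G_{\tau(s)}.
\end{equation}

By \eqref{closed} and the disjointness of the cubes $B''$, $B\in U$,
$$
    G_UT=G_U\,T_{\CC(U)}\,T_{J\setminus\CC(U)}
        =\Big(\prod_{B\in U}F_B\Big)\,T_{J\setminus\CC(U)}.
$$
Expand each $F_B$ by \eqref{split}, and write each factor of
$T_{J\setminus\CC(U)}$ as $I-Q_B$. This gives the first identity in \eqref{key}.

For the second identity it suffices to show that $M_sP_{E'}=0$ for every block
$E\in f(U)\cup Z$. In both cases
$$
   M_s=\widetilde M\,Q_E\,Q_{Z_1}
$$
for some operator $\widetilde M$ and some $Z_1\subset Z$. If $E=f(B)$, we move
$F_{B,E}=F_{B,E}Q_E$ to the right end of the product over $U$ and take $Z_1=Z$.
If $E\in Z$, we let $Z_1$ consist of the blocks of $Z$ of larger color than $E$.
Now $Q_{Z_1}$ is a product of at most $d+1$ layers of width $L$. So
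$Q_EQ_{Z_1}P_{E'}=0$ by Lemma~\ref{lemcone}, and \eqref{key} is proved.

We also need to count steps. For every sparse family $U_1$,
\begin{equation}\label{count}
\begin{gathered}
   \text{at most $\kappa^{|U_1|}$ steps $(U,f,Z)$ have target $U_1$,}\\
   \text{and each of them satisfies }|U|+|Z|\leq\kappa|U_1|.
\end{gathered}
\end{equation}
Indeed, by maximality of the target, each block of $f(U)\cup Z$ is at distance
at most $(4d+4)L$ from a block of $U_1$. Each $B\in U$ is at distance at most
$(2d+2)L$ from $f(B)$, and hence at most $(6d+7)L$ from a block of $U_1$. So $U$
and $Z$ are disjoint subsets of a family of at most $b|U_1|$ blocks determined
by $U_1$. There are at most $4^{b|U_1|}$ choices of $(U,Z)$, and then at most
$b^{b|U_1|}$ choices of $f$. This proves \eqref{count}. In particular, the only
step with empty target is the {\em trivial} step, for which $U=Z=\emptyset$ and
$M_s=I$.

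\smallskip
4. We now expand $P$. Put $P_0=P_AP_{\Lambda\setminus A}$, so that
$$
    \rank_AP_0=1,\qquad PP_0=P,\qquad\|P-P_0\|\leq1.
$$
Let $J_\partial$ be the set of blocks $B$ for which $B'$ meets both $A$ and
$\Lambda\setminus A$. For such $B$ the box $B'\cap\Lambda$ contains an edge of
$\partial A$. Therefore
$$
    N:=|J_\partial|\leq b\,|\partial A|.
$$
If $B\notin J_\partial$, then $P_{B'}P_0=P_0$. Consequently
\begin{equation}\label{root}
    G_UP_0=0\qquad\text{unless }U\subset J_\partial.
\end{equation}

A {\em history} of length $k\geq0$ is a sequence $\hs=(s_1,\dots,s_k)$ of steps
such that $s_i$ has source $U_{i-1}$ and target $U_i$, where
$$
    U_0=\emptyset,\qquad U_1,\dots,U_k\neq\emptyset,\qquad U_k\subset J_\partial.
$$
Its {\em order} is $|\hs|=|U_1|+\dots+|U_k|$, and its operator is
$M_\hs=M_{s_1}\cdots M_{s_k}$. The empty history has order $0$ and operator $I$.

Apply \eqref{key} $j$ times to $T^j=G_\emptyset T^j$, starting from the left.
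This writes $T^j$ as the sum of $M_{s_1}\cdots M_{s_j}G_{\tau(s_j)}$ over all
sequences of $j$ steps in which the first source is empty and each further
source is the preceding target. A nontrivial step has a nonempty target, and so
is followed only by nontrivial steps. Deleting the initial trivial steps and
using \eqref{root}, we obtain
\begin{equation}\label{Tj}
    T^jP_0=\sum_{\hs\text{ of length}\leq j}M_\hs P_0.
\end{equation}

There are at most $2^N\kappa^n$ histories of order $n$. To see this, use
\eqref{count} to label the steps with a given target $U$ by distinct words of
length $|U|$ in an alphabet of $\kappa$ letters. Concatenating the labels of
$s_k,s_{k-1},\dots,s_1$ gives a word of length $n$. This word and the set
$U_k\subset J_\partial$ determine the history. Namely, the first $|U_k|$ letters
determine $s_k$ and hence $U_{k-1}$, the next $|U_{k-1}|$ letters determine
$s_{k-1}$, and so on.

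By \eqref{Ms}, a history of order $n$ satisfies
$$
   \|M_\hs\|\leq\eps^{\,n-|U_k|}\leq\eps^{\,n-N}.
$$
Since $\kappa\eps=(2\kappa)^{-p}\leq\frac12$, the sum over all histories
converges absolutely. Letting $j\to\infty$ in \eqref{Tj} and using
\eqref{limit}, we arrive at the expansion
\begin{equation}\label{expansion}
     P=\sum_{\hs}M_\hs P_0.
\end{equation}
For $m\geq0$, let $K^{(m)}$ be the part of this sum with $|\hs|\leq m$. Then
\begin{equation}\label{error}
    \|P-K^{(m)}\|\leq(2/\eps)^N\sum_{n>m}(\kappa\eps)^n
      \leq2\,(2/\eps)^N\,(2\kappa)^{-p(m+1)}.
\end{equation}
In a nonempty history $M_{s_1}=\pm Q_Z$ with $Z\neq\emptyset$, and so
$PM_\hs=0$. Hence
$$
   PK^{(m)}=PP_0=P.
$$

\smallskip
5. It remains to estimate the rank of $K^{(m)}$. Let $\rho=(4d+5)L$ be the side
of the cubes $B''$. By \eqref{Ms} and \eqref{count}, the operator of a history
of order $n$ is, up to sign, a product of at most $\kappa n$ factors. Each
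factor is supported in a cube of side $\rho$. Put
$$
   w=\lceil2\kappa\rho^d\log_2q\rceil,\qquad
   A_i=\{x\in\Lambda:\dist(x,A)\leq i\rho\},\quad 1\leq i\leq w.
$$
Say that a cube is {\em cut} by $A_i$ if it meets both $A_i$ and
$\Lambda\setminus A_i$. A cube of side $\rho$ is cut by at most one of the
$A_i$. So for each history there is an $i$ for which at most $\kappa n/w$ of the
supporting cubes are cut by $A_i$. The corresponding factors have $\rank_{A_i}$
at most $q^{2\rho^d}$, and all the others have $\rank_{A_i}$ at most $1$. Thus
$$
    \rank_{A_i}M_\hs\leq q^{2\rho^d\kappa n/w}\leq2^n.
$$
Expanding in matrix units on $A_i\setminus A$, we conclude that for every
history of order $n$
$$
    \rank_A(M_\hs P_0)\leq\rank_AM_\hs\leq q^{2|A_w\setminus A|}\,2^n.
$$

If $y\in A_w\setminus A$, choose $x\in A$ at distance at most $w\rho$ from $y$.
The smallest box containing $x$ and $y$ lies in $\Lambda$ and contains an edge
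of $\partial A$. Therefore $|A_w\setminus A|\leq(2w\rho+1)^d|\partial A|$.
Summing over the histories of order at most $m$ and recalling \eqref{error}, we
find a constant $C_1=C_1(d,q,r,\gamma,p)$ such that, for all $m\geq0$,
$$
   \rank_AK^{(m)}\leq e^{C_1|\partial A|}(2\kappa)^m,\qquad
   \|P-K^{(m)}\|\leq e^{C_1|\partial A|}(2\kappa)^{-p(m+1)}.
$$

If $R<e^{C_1|\partial A|}$, take $K_R=P_0$. Otherwise take $K_R=K^{(m)}$, where
$m$ is the largest integer with $e^{C_1|\partial A|}(2\kappa)^m\leq R$. In both
cases \eqref{approx} holds with $C=(p+1)C_1$. This proves
Theorem~\ref{thmapprox}.

\smallskip
Let us justify Remark~\ref{remferm}. For fermions, all operators in parts 1--4
are even. They therefore commute when their supports are disjoint, and this is
the only property of the tensor product used there. In part~5, order the sites
so that $A,A_1,\dots,A_w$ are initial segments, and apply the Jordan--Wigner
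transformation. An even operator supported on one side of such a cut has rank at
most $1$ across it. An operator supported in $\rho^d$ sites is a combination of
at most $q^{2\rho^d}$ monomials in Majorana operators, each of rank $1$. So the
rank estimates are unchanged.

\subsection{Proof of Theorem \ref{thmarea}}\label{sub2}
We may assume $|\partial A|\geq1$ and, by monotonicity, $\alpha\leq\frac12$.
Apply Theorem~\ref{thmapprox} with $p=\max(1/\alpha,3/\eta)$, and write
$\Gamma\geq1$ for the factor $e^{C|\partial A|}$ in \eqref{approx}. Product
vectors and Schmidt ranks refer to $\HH_A\otimes\HH_{\Lambda\setminus A}$. The
operator $K_R$ multiplies the Schmidt rank by at most $R$. A vector $u$ of
Schmidt rank at most $n$ is a combination of unit product vectors with
nonnegative coefficients whose sum is at most $\sqrt n\,\|u\|$.

\smallskip
1. Suppose that a ground state $\psi$ has the form
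\begin{equation}\label{seed}
    \psi=Pu_0,\qquad\text{$u_0$ of Schmidt rank at most $n$},\qquad
    \|u_0\|\leq6\Gamma n^3.
\end{equation}
We show that then
\begin{equation}\label{entbound}
    S_\alpha(\psi,A)\leq(1+\eta)\log n+C_2|\partial A|,
\end{equation}
where $C_2$ depends only on $d,q,r,\gamma,\alpha,\eta$.

Let $R_0=\lceil(6\Gamma^2n^3)^{1/p}\rceil$. For an integer $k\geq1$, the vector
$K_{kR_0}u_0$ has Schmidt rank at most $knR_0$. By \eqref{approx} it is at
distance at most $k^{-p}$ from $\psi$. The best approximation of a given Schmidt
rank is the truncated Schmidt decomposition, so
$$
     \sum_{i>knR_0}\mu_i\leq k^{-2p},\qquad k\geq1.
$$
Divide the indices into consecutive groups of size $nR_0$ and apply H\"older's
inequality in each group. Since $p\alpha\geq1$, we get
$$
    \sum_i\mu_i^\alpha\leq(nR_0)^{1-\alpha}\Big(1+\sum_{k\geq1}k^{-2p\alpha}\Big)
       \leq3\,(nR_0)^{1-\alpha}.
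$$
Thus $S_\alpha(\psi,A)\leq\log(nR_0)+2\log3$. This implies \eqref{entbound},
because $3/p\leq\eta$.

\smallskip
2. To prove (i), let $\varphi$ maximize $\|P\varphi\|$ among unit product
vectors, and let $\zeta>0$ be the maximum. The vector $u=K_R\varphi$ has Schmidt
rank at most $R$. It satisfies $Pu=P\varphi$ and $\|u\|\leq\zeta+\Gamma/R$.
Hence
$$
    \zeta=\|Pu\|\leq\zeta\sqrt R\,\|u\|\leq\zeta\sqrt R\,(\zeta+\Gamma/R).
$$
With $R=\lceil4\Gamma^2\rceil$ this gives
$\zeta\geq1/(2\sqrt R)\geq1/(6\Gamma)$. So the ground state
$\psi=P\varphi/\zeta$ satisfies \eqref{seed} with $n=1$, and (i) follows from
\eqref{entbound}.

\smallskip
3. To prove (ii), choose unit product vectors $\varphi_1,\dots,\varphi_D$ which
maximize $|\det(P\varphi_1,\dots,P\varphi_D)|$, the determinant being taken in
$\ker H$. The maximum is positive, since product vectors span $\HH_\Lambda$.
Define
$$
   \Phi:\C^D\to\HH_\Lambda,\qquad\Phi a=\sum_ka_k\varphi_k.
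$$
Then $\|\Phi\|\leq\sqrt D$, every $\Phi a$ has Schmidt rank at most $D$, and
$P\Phi:\C^D\to\ker H$ is invertible. Let $\sigma>0$ be the least singular value
of $P\Phi$. Choose unit vectors $v\in\C^D$ and $\chi\in\ker H$ with
$P\Phi v=\sigma\chi$ and $\Phi^*\chi=\sigma v$.

Let $\varphi$ be any unit product vector. By Cramer's rule and maximality,
$P\varphi=P\Phi a$ with $|a_k|\leq1$ for all $k$. Therefore
\begin{equation}\label{overlap}
    |\langle\chi,\varphi\rangle|=|\langle\Phi^*\chi,a\rangle|\leq\sigma\sqrt D.
\end{equation}
The vector $u=K_R\Phi v$ has Schmidt rank at most $DR$. It satisfies
$Pu=\sigma\chi$ and $\|u\|\leq\sigma+\sqrt D\,\Gamma/R$. Applying
\eqref{overlap} to the terms of its Schmidt decomposition, we obtain
$$
   \sigma=\langle\chi,u\rangle
     \leq\sigma\sqrt D\,\sqrt{DR}\,\big(\sigma+\sqrt D\,\Gamma/R\big).
$$
With $R=\lceil4\Gamma^2D^3\rceil$ this gives
$$
    \sigma\geq\frac1{2D\sqrt R}\geq\frac1{6\Gamma D^{5/2}}.
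$$
Every ground state equals $P\Phi a$ for some $a$ with $\|a\|\leq1/\sigma$. So it
satisfies \eqref{seed} with $u_0=\Phi a$ and $n=D$. Now (ii) follows from
\eqref{entbound}.

\subsection{Proof of Corollary \ref{corinf}}\label{sub3}
The GNS space is separable and factorizes as $\HH_A\otimes\HH'$, with the
observables outside $A$ acting on $\HH'$. Let $\Lambda_n$ be boxes increasing to
$\Z^d$, each containing $A$ and its neighbors. Since $P_{\Lambda_n}\Omega=\Omega$,
condition \eqref{ff} holds in every $\Lambda_n$. By assumption the projections
$P_{\Lambda_n}$ decrease strongly to the projection $P$ onto $\C\Omega$.

Fix $p$ and $R$, and let $K_{R,n}$ be given by Theorem~\ref{thmapprox} in
$\Lambda_n$. Write
$$
   K_{R,n}=\sum_{i=1}^{R'}a_{n,i}\otimes b_{n,i},\qquad R'=\min(R,q^{2|A|}),
$$
where $a_{n,1},\dots,a_{n,R'}$ are orthonormal in the Hilbert--Schmidt inner
product. The $K_{R,n}$ are bounded uniformly in $n$, and hence so are the
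$b_{n,i}$. Along a subsequence the $a_{n,i}$ converge in norm and the $b_{n,i}$
converge in the weak operator topology. The resulting weak limit $K_R$ has
$\rank_AK_R\leq R$. Since $PK_{R,n}=PP_{\Lambda_n}K_{R,n}=P$, we have $PK_R=P$.
The norm bound in \eqref{approx} is preserved under weak limits.

Thus \eqref{approx} holds in the GNS space. Parts 1 and 2 of
subsection~\ref{sub2} now apply without change, the maximum $\zeta$ being the
largest Schmidt coefficient of $\Omega$. This proves the bound.

For the last assertion, note that the states vanishing on all $h_X$ form a face
of the state space. If $\omega$ is the only such state, it is pure, and its GNS
representation is irreducible. A unit vector annihilated by all $h_X$ then
defines the state $\omega$, and so is a multiple of $\Omega$.

\subsection{Proof of Lemmas \ref{lemdl} and \ref{lemcone}}\label{sub4}
For Lemma~\ref{lemdl} we follow \cite{AAV}. Enumerate the terms of $H_B$ so that
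$W_B=(I-h_n)\cdots(I-h_1)$. Take $\varphi_0\perp\ker H_B$ and put
$\varphi_j=(I-h_j)\varphi_{j-1}$. All $\varphi_j$ are orthogonal to $\ker H_B$,
and
$$
   \sum_j\|h_j\varphi_{j-1}\|^2=\|\varphi_0\|^2-\|\varphi_n\|^2.
$$
Write $j\sim i$ if the supports of $h_i$ and $h_j$ meet. We have
$h_i\varphi_i=0$. For $j>i$,
$$
  \|h_i\varphi_j\|\leq
  \begin{cases}\|h_i\varphi_{j-1}\|+\|h_j\varphi_{j-1}\|,& j\sim i,\\
               \|h_i\varphi_{j-1}\|,&\text{otherwise}.\end{cases}
$$
Hence $\|h_i\varphi_n\|^2\leq g\sum_{j\sim i}\|h_j\varphi_{j-1}\|^2$. Summing
over $i$ and using \eqref{gap}, we get
$$
   \gamma\|\varphi_n\|^2\leq\sum_i\|h_i\varphi_n\|^2
       \leq g^2\big(\|\varphi_0\|^2-\|\varphi_n\|^2\big).
$$
That is, $\|W_B\varphi_0\|\leq\theta\|\varphi_0\|$. Since $W_BP_B=P_BW_B=P_B$,
the lemma follows.

For Lemma~\ref{lemcone}, go through the layers of $W$ from left to right. Call a
factor {\em linked} if its support meets $X$ or meets the support of a linked
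factor in an earlier layer. A factor which is not linked commutes with $O$ and
with all linked factors to its left. Hence $OW=W_1OW_2$, where $W_2$ is the
ordered product of the linked factors and $W_1$ is that of the others. The
support $Y$ of a linked factor in the $i$th layer lies within distance $it$ of
$X$, and so $Y\subset V$. Since $P_V=P_YP_V$, this factor multiplies $P_V$ by
$0$ or $1$. Therefore $OW_2P_V$ is a multiple of $OP_V=OP_XP_V=0$. This
completes the proof.

\end{document}
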